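\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,dsfont,geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{{\mathbb T^d}}
\newcommand{\n}{\nabla}
\newcommand{\p}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathds 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{section}{part}

\title[Sharp partial regularity in optimal control]{Optimal sets in bilinear control problems: sharp partial regularity in every dimension}
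\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the maximisation of $\int j(x,\theta_m)$, where $-\Delta\theta_m-|\n\theta_m|^2=m+Q(x,\theta_m)$ and $0\le m\le1$, with either a constraint or a penalty on $\int m$. Ferreri, Mazari-Fouquer \& Prunier showed that optimal controls are characteristic functions of sets. They proved that these sets are regular in the plane and, for the penalised problem only, regular outside a set of dimension $d-2$ when $d\ge3$. We prove that, for both problems and in every dimension, optimal sets have finite perimeter and are regular outside a closed set of Minkowski dimension at most $d-3$. Examples with smooth data show that $d-3$ is optimal for every $d\geq 3$. The bound also holds for the composite membrane problem and for minimisers of the unstable obstacle problem. The main step is a monotonicity estimate for the difference between a solution and a planar cross with logarithmic growth.
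\end{abstract}

\maketitle

\textbf{Keywords:} Bilinear optimal control, unstable obstacle problem, singular set, monotonicity formulas.

\textbf{AMS Subject Classification:} 35R35, 49N60, 49J30, 35B65.

\part{Introduction}

\section{Main results}

\subsection{Aim of the paper and informal statement of the results}
In \cite{FMP}, Ferreri, Mazari-Fouquer \& Prunier relate monotone bilinear control problems to unstable free boundary problems, and deduce the first general regularity theorem for their optimal sets. In dimension $d\ge3$, their theorem gives no regularity under a volume constraint. Under a volume penalty, it allows a singular set of dimension $d-2$. We determine the optimal dimension for both problems.
\begin{enumerate}
\item \underline{Regularity:} every optimal set has finite perimeter, and its boundary is regular outside a set of dimension at most $d-3$.
\item \underline{Sharpness:} for every $d\ge3$, there are problems with smooth data whose unique optimal set is singular along a $(d-3)$-dimensional set.
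\end{enumerate}

\subsection{Setting and precise statements}
Let $d\ge2$, $\T=\R^d/\Z^d$ and $\alpha\in(0,1)$. The data $Q,j:\T\times\R\to\R$ satisfy the following assumptions.
\begin{itemize}
\item[$(H_1)$] $Q$ and $j$ are $\mathscr C^2$ in $\theta$, with locally bounded $\theta$-derivatives of order at most two. Moreover $Q,\partial_\theta Q,\partial_\theta j\in\mathscr C^{0,\alpha}_{\rm loc}(\T\times\R)$.
\item[$(H_2)$] $\partial_\theta Q<0$. Uniformly in $x$, $Q\to-\infty$ as $\theta\to+\infty$ and $Q\to0$ as $\theta\to-\infty$.
\item[$(H_3)$] $\partial_\theta j\ge0$, and $\partial_\theta j(\cdot,\theta(\cdot))\not\equiv0$ for every continuous function $\theta$.
\end{itemize}
Let $\mathcal M_0=\{m\in L^\infty(\T):0\le m\le1,\ m\not\equiv0\}$. For $m\in\mathcal M_0$, the equation
\begin{equation}\label{Eq:State}
-\Delta\theta_m-|\n\theta_m|^2=m+Q(x,\theta_m)\quad\text{in }\T
\end{equation}
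has a unique solution, which lies in $W^{2,p}(\T)$ for all $p<\infty$ \cite{BHR,FMP}. We leave out the zero control, which has neither a state nor a free boundary. Set $J(m)=\int_\T j(x,\theta_m)$. Given $m_0\in(0,1)$ or $c>0$, we study
\begin{gather}
\max\Big\{J(m):\ m\in\mathcal M_0,\ \int_\T m=m_0\Big\},\tag{$P_{\rm constr}$}\label{Eq:Pc}\\
\max\Big\{J(m)-c\int_\T m:\ m\in\mathcal M_0\Big\}.\tag{$P_{\rm penal}$}\label{Eq:Pp}
\end{gather}
For $\Theta=e^{\theta_m}$, \eqref{Eq:State} is the bilinear equation $-\Delta\Theta=m\Theta+\Theta Q(x,\ln\Theta)$. The choice $Q=-e^\theta$, $j=e^\theta$ gives the total population size in the logistic model.

The switching function of a maximiser $m^*$ with state $\theta$ is the solution $\eta$ of
\begin{equation}\label{Eq:Switch}
-\Delta\eta+2\dv(\eta\n\theta)-\partial_\theta Q(x,\theta)\eta=\partial_\theta j(x,\theta)\quad\text{in }\T.
\end{equation}
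We write $\partial^eE$ for the set of points all of whose neighbourhoods meet both $E$ and its complement in positive measure. For a $\mathscr C^1$ function $u$ we set
\[\Sigma(u)=\{u=0\}\cap\{\n u=0\}.\]

\begin{theorem}[Regularity of optimal sets]\label{Th:Main}
Assume $(H_1)$--$(H_3)$, and let $m^*$ solve \eqref{Eq:Pc} or \eqref{Eq:Pp}. There is a constant $c$, equal to the penalty in the second case, such that $m^*=\one_{E^*}$ with $E^*=\{u>0\}$ and $u=\eta-c$. Furthermore:
\begin{enumerate}
\item \underline{Perimeter:} $\mathscr H^{d-1}(\{u=0\})<\infty$. In particular, $E^*$ has finite perimeter.
\item \underline{Regular part:} $\partial^eE^*\setminus\Sigma(u)=\{u=0\}\setminus\Sigma(u)$ is a $\mathscr C^{2,\alpha}$ hypersurface.
\item \underline{Singular part:} $\Sigma(u)$ is empty if $d=2$. If $d\ge3$, its upper Minkowski dimension, and hence its Hausdorff dimension, is at most $d-3$.
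\end{enumerate}
\end{theorem}

\begin{theorem}[Sharpness]\label{Th:Sharp}
For every $d\ge3$ there are $\mathscr C^\infty$ data satisfying $(H_1)$--$(H_3)$, and numbers $m_0$ and $c$, such that \eqref{Eq:Pc} and \eqref{Eq:Pp} have the same unique solution $\one_{E^*}$, with the following property. At every point of a $(d-3)$-dimensional torus, the blow-up of $E^*$ is the cone $\{x_1^2+x_2^2>2x_3^2\}$.
\end{theorem}

\begin{remark}[On the assumptions]
The statements of \cite{FMP} ask only for bounded dependence on $x$. Their proofs, however, use that $\eta>0$ and that the coefficients of the free boundary equation belong to every $W^{1,p}$. Assumption $(H_3)$ and the H\"older condition in $(H_1)$ are there to ensure that $\eta>0$ and that these coefficients are H\"older continuous.
\end{remark}

\subsection{The underlying unstable free boundary problem}
The function $u=\eta-c$ solves an equation of the form
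\begin{equation}\label{Eq:FB}
-\Delta u=F\one_{\{u>0\}}+G,\qquad F,G\in\mathscr C^{0,\alpha}_{\rm loc},\quad F>0.
\end{equation}
Optimality will enter through a single inequality. We say that $u$ satisfies \eqref{Eq:S} in a ball $\B$, with constant $\Lambda$, if
\begin{equation}\label{Eq:S}\tag{S}
\int_\B(|v|-|u|)_+\le\Lambda\int_\B|\n v|^2\qquad\text{for all }v\in H^1_0(\B).
\end{equation}
We say that \eqref{Eq:S} holds locally if every point is the centre of such a ball, for some $\Lambda$. No smallness of $\Lambda$ is required.

\begin{theorem}\label{Th:FB}
Let $u$ solve \eqref{Eq:FB} in an open set $\Omega\subset\R^d$ and satisfy \eqref{Eq:S} locally. Then $\{u=0\}$ has locally finite $\mathscr H^{d-1}$ measure, and $\{u=0\}\setminus\Sigma(u)$ is a $\mathscr C^{2,\alpha}$ hypersurface. If $d=2$, then $\Sigma(u)=\emptyset$. If $d\ge3$, every compact subset of $\Sigma(u)$ has upper Minkowski dimension at most $d-3$.
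\end{theorem}

\begin{corollary}\label{Co:Other}
The conclusions of Theorem \ref{Th:FB} hold in the following two cases.
\begin{enumerate}
\item \underline{Unstable obstacle problems:} $u$ is a local minimiser of $\int|\n u|^2-2fu_+-2gu_-$, where $f,g\in\mathscr C^{0,\alpha}$ and $f+g>0$.
\item \underline{Composite membranes:} $\Omega$ is a bounded domain, $\kappa>0$, and $m^*$ minimises the first Dirichlet eigenvalue of $-\Delta-\kappa m$ under the constraints $0\le m\le1$ and $\int_\Omega m=m_0\in(0,|\Omega|)$. Here $u=\phi-c$, where $\phi$ is the positive eigenfunction and $m^*=\one_{\{\phi>c\}}$.
\end{enumerate}
\end{corollary}

\subsection{Main ideas of the proof}
A change of volume $V$ made in a small ball can be compensated elsewhere at a cost $O(V^2)$. Since points have zero capacity, this cost is small compared with the second-order gain. Hence both problems lead to \eqref{Eq:S}.

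The real difficulty is to go below $d-2$. At a singular point, $u$ may grow like $r^2|\ln r|$ and have the harmonic cross $x_1^2-x_2^2$ as its normalised blow-up. The critical set of this polynomial has dimension $d-2$. Moreover \eqref{Eq:S} is lost in the normalisation, so dimension reduction cannot exclude it.

We therefore compare $u$ with an exact planar solution $\p\approx M(x_1^2-x_2^2)$, $M\gg1$, and measure their difference by an excess $Z$. There are three steps.
\begin{enumerate}
\item Inequality \eqref{Eq:S} forces $Z\ge e^{-C\sqrt M}$.
\item The excess at one scale controls the sum, over many \emph{larger} scales, of the failure of $u-\p$ to be $2$-homogeneous. If this failure were frequent, the excess would grow exponentially as the scale decreases. So it is rare.
\item The difference with a nearly optimal $\p$ cannot be almost homogeneous about $d-1$ affinely independent singular points. Thus, at most scales, $\Sigma(u)$ is close to a $(d-3)$-plane.
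\end{enumerate}
In the second step we cannot treat $u-\p$ as almost harmonic, because its Laplacian may concentrate on the axis of the cross. We use Pohozaev identities along vector fields adapted to $\p$ to show that this concentration has a favourable sign.

\subsection{Plan of the article}
Part \ref{Pa:Control} reduces Theorem \ref{Th:Main} and Corollary \ref{Co:Other} to Theorem \ref{Th:FB}. Part \ref{Pa:Cross} contains the analysis near a cross. Theorems \ref{Th:FB} and \ref{Th:Sharp} are proved in Part \ref{Pa:Sing}. Three preparatory lemmas are proved in the appendix.

\subsection{Notation}
\begin{itemize}
\item $\B_r(x)$ is an open ball, and $\B_r=\B_r(0)$. We use $\lesssim$ and $\simeq$ for inequalities up to constants.
\item $u_r=u(r\,\cdot)/r^2$ and $Yu=x\cdot\n u-2u$, so that $r\partial_ru_r=Yu_r$.
\item $\mathcal P$ is the space of $2$-homogeneous harmonic polynomials, with the scalar product of $L^2(\partial\B_1)$. We denote by $\Pi u$ the orthogonal projection of $u|_{\partial\B_1}$ on $\mathcal P$.
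\item We write $x=(y,z)\in\R^2\times\R^{d-2}$ and $q=y_1^2-y_2^2$. The polar coordinates of $y$ are $(s,\vartheta)$, and $\n_\vartheta=s^{-1}\partial_\vartheta$.
\end{itemize}

\section{Earlier work, comments and open problems}

\subsection{State of the art}
\subsubsection{Bilinear control}
The bang-bang property for the total population size is due to Mazari, Nadin \& Privat \cite{MNP}. The work closest to ours is \cite{FMP}. We take from it the formulation \eqref{Eq:State}, the reduction to \eqref{Eq:FB}, and the lower bound on the second variation by an $H^{-1}$ norm. We reprove these in the form we need. For $d=2$, Theorem \ref{Th:Main} is contained in \cite{FMP}, except that we also rule out critical zeros of $u$ outside $\partial^eE^*$.

\subsubsection{Unstable obstacle problems}
For $-\Delta u=\one_{\{u>0\}}$, Monneau \& Weiss \cite{MW} proved that minimisers are regular in the plane and that $\dim_{\mathscr H}\Sigma(u)\le d-2$. Their paper also states full regularity in higher dimensions. That part of the argument has a gap, noticed by Chanillo, Kenig \& To; see the introduction of \cite{ASW2}. Cross singularities were constructed by Andersson \& Weiss \cite{AW} and analysed in \cite{ASW1}. Andersson, Shahgholian \& Weiss found stable conical singularities in $\R^3$ \cite{ASW2}, and showed that cross points lie locally in a $\mathscr C^1$ manifold of dimension $d-2$ \cite{ASW3}. The bound $d-2$ for the two-phase equation is due to Soave \& Terracini \cite{ST}. For the composite membrane, see \cite{Sh,CK} and the planar theorem of \cite{CKT}. We know of no earlier bound below $d-2$ for any of these problems when $d\geq3$.

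\subsubsection{Origin of the tools}
The study of $\Pi u_r$ comes from \cite{ASW1,ASW2}, and the symmetric fixed point construction from \cite{AW}. The singularity in Theorem \ref{Th:Sharp} is the one of \cite{ASW2}; what we add is that it occurs in a global optimiser of a control problem. Monotonicity formulas for the difference between a solution and its blow-up were used for the classical obstacle problem by Monneau \cite{Mo} and by Figalli \& Serra \cite{FS}. Formulas of Weiss type \cite{We} with an exponent above the natural one appear in \cite{ST}. Our bound on the radial derivative is in the spirit of Hardt \& Simon \cite{HS}, and our weight is convexified as in Carleman estimates. Cone splitting and the counting of scales follow Cheeger \& Naber \cite{CN}.

\subsection{Open problems}
We do not prove that $\mathscr H^{d-3}(\Sigma(u))<\infty$. In particular, for $d=3$ we obtain a set of dimension zero, which we have not shown to be finite. Also, the cost in Theorem \ref{Th:Sharp} depends on $x$. We do not know whether singularities occur for the total population size itself.

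\part{From optimality to the free boundary problem}\label{Pa:Control}

\section*{Plan of the part}
We first show, in an abstract setting, that a volume constraint is no obstacle to \eqref{Eq:S}. We then treat the control problems and the two problems of Corollary \ref{Co:Other}.

\section{Removing the volume constraint}
We set $\|h\|_{H^{-1}(\B)}=\sup\{\int hv:v\in H^1_0(\B),\ \|\n v\|_{L^2}\le1\}$.

\begin{proposition}\label{Pr:Volume}
Let $\Omega$ be $\T$ or a connected open subset of $\R^d$, $d\geq2$. Let $u$ be locally Lipschitz, and let $\one_{\{u>0\}}\le m^*\le\one_{\{u\ge0\}}$ with $m^*\not\equiv0$ and $m^*\not\equiv1$. Assume that any two distinct points are the centres of disjoint balls $\B^0,\B^1\Subset\Omega$ such that, for some $\beta>0$,
\begin{equation}\label{Eq:TwoBalls}
\int|u||h|\ge\beta\|h\|_{H^{-1}(\B^0)}^2
\end{equation}
whenever $h$ is supported in $\B^0\cup\B^1$, $0\le m^*+h\le1$ and $\int h=0$. Then \eqref{Eq:S} holds locally. If \eqref{Eq:TwoBalls} holds without the condition $\int h=0$, the case $m^*\equiv1$ may be included.
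\end{proposition}

\begin{proof}
Fix $x_0$. Since $\Omega\setminus\{x_0\}$ is connected, there is $x_1\ne x_0$ such that $m^*\not\equiv0$ and $m^*\not\equiv1$ in every ball centred at $x_1$. Let $\B^0,\B^1$ be the balls associated with $x_0,x_1$.

\emph{Step 1: the cost of a change of volume.} We claim that, for small $t>0$,
\begin{equation}\label{Eq:Reservoir}
\int_{\B^1\cap\{|u|\le t\}}m^*\gtrsim t,\qquad\int_{\B^1\cap\{|u|\le t\}}(1-m^*)\gtrsim t.
\end{equation}
By symmetry we consider the first bound. It is clear if $\int_{\B^1\cap\{u=0\}}m^*>0$. Otherwise both $\{u>0\}$ and $\{u\le0\}$ have positive measure in $\B^1$. The Poincar\'e inequality then gives
\[t\lesssim\int_{\B^1}|\n\min(u_+,t)|\lesssim|\B^1\cap\{0<u<t\}|,\]
which proves the claim.

\emph{Step 2: absorbing this cost.} Let $h$ be supported in $\B_r(x_0)$, with $0\le m^*+h\le1$, and let $V=\int h$. If $r$ is small, we apply \eqref{Eq:Reservoir} with $t\simeq|V|$. We obtain $h_1$, supported in $\B^1$, such that $0\le m^*+h_1\le1$, $\int h_1=-V$ and $\int|u||h_1|\le CV^2$. Applying \eqref{Eq:TwoBalls} to $h+h_1$ gives
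\[\int|u||h|+CV^2\ge\beta\|h\|^2_{H^{-1}(\B^0)}.\]
Now $V^2\le\operatorname{cap}(\B_r(x_0),\B^0)\|h\|^2_{H^{-1}(\B^0)}$, and this capacity tends to $0$ with $r$. For small $r$ we thus have $\int|u||h|\ge\frac\beta2\|h\|_{H^{-1}(\B^0)}^2$. In the absence of the condition $\int h=0$, this holds by assumption.

\emph{Step 3: duality.} Let $v\in H^1_0(\B_r(x_0))$. Take for $h$ either $(1-m^*)\one_{\{|v|>|u|\}}$ or $-m^*\one_{\{|v|>|u|\}}$. Both have a constant sign, so
\[\int|h|(|v|-|u|)\le\|h\|_{H^{-1}(\B^0)}\|\n v\|_{L^2}-\frac\beta2\|h\|^2_{H^{-1}(\B^0)}\le\frac1{2\beta}\int|\n v|^2.\]
The sum of these two inequalities is \eqref{Eq:S}.
\end{proof}

If \eqref{Eq:S} holds in $\B$, we may take for $v$ a cut-off function multiplied by $2t$. This gives
\begin{equation}\label{Eq:Sublevel}
|\{|u|\le t\}\cap\B'|\le C(\B')\,t\qquad\text{for }\B'\Subset\B\text{ and }t>0.
\end{equation}
In particular $|\{u=0\}|=0$. In Proposition \ref{Pr:Volume} we therefore have $m^*=\one_{\{u>0\}}$ a.e.

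\section{Reduction of the optimisation problems to Theorem \ref{Th:FB}}

\begin{proof}[Proof of Theorem \ref{Th:Main}, assuming Theorem \ref{Th:FB}]
Let $\theta=\theta_{m^*}$ and $\mathcal L=-\Delta-2\n\theta\cdot\n-\partial_\theta Q(x,\theta)$. By $(H_2)$, $\mathcal L$ is invertible and satisfies the maximum principle. Equation \eqref{Eq:Switch} reads $\mathcal L^*\eta=\partial_\theta j(x,\theta)$. It has a unique solution, which lies in every $W^{2,p}$ and is positive by $(H_3)$. Using \eqref{Eq:State} to eliminate $\Delta\theta$, we find
\begin{equation}\label{Eq:Eta}
-\Delta\eta=2\eta m^*+G,\qquad G=\partial_\theta j+\eta\,\partial_\theta Q-2\n\eta\cdot\n\theta+2\eta(|\n\theta|^2+Q)\in\mathscr C^{0,\alpha}.
\end{equation}

Let $m=m^*+h\in\mathcal M_0$ and $\zeta=\theta_m-\theta$. We first check that $\|\zeta\|_{\mathscr C^1}\to0$ as $\|h\|_{L^1}\to0$. The function $\theta_m$ is bounded above by the maximum principle, and has bounded oscillation by the Harnack inequality for $e^{\theta_m}$. It cannot tend to $-\infty$, since $\int Q(x,\theta_m)\le-\int m$. The convergence then follows from $W^{2,p}$ estimates and uniqueness.

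We have $\mathcal L\zeta=h+|\n\zeta|^2+O(\zeta^2)$. For small $\|h\|_{L^1}$, this gives $\|h\|_{H^{-1}(\T)}\lesssim\|\zeta\|_{H^1}\lesssim\|h\|_{L^2}$. Multiplying the same equation by $\eta$, we obtain
\begin{equation}\label{Eq:Expansion}
J(m)-J(m^*)=\int\eta h+\int\eta|\n\zeta|^2+O\Big(\int\zeta^2\Big).
\end{equation}
Replace $h$ by $th$ and let $t\to0$. We see that $m^*$ maximises $\int\eta m$, respectively $\int(\eta-c)m$, among admissible controls. Hence $\one_{\{u>0\}}\le m^*\le\one_{\{u\ge0\}}$, where $u=\eta-c$ and $c$ is a Lagrange multiplier in the constrained case. In particular $uh=-|u||h|$.

Suppose now that $h$ is supported in $\B_r(x_0)\cup\B_r(x_1)$. We claim that $\|\zeta\|_{L^2}=o(\|\n\zeta\|_{L^2})$ as $r\to0$, uniformly in $h$. If not, a sequence of functions $\zeta/\|\zeta\|_{L^2}$ converges weakly in $H^1$ to some $\zeta_\infty\ne0$, and $\mathcal L\zeta_\infty=0$ away from $x_0$ and $x_1$. Points have zero capacity, so this equation holds on $\T$. This contradicts the invertibility of $\mathcal L$.

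For small $r$, optimality and \eqref{Eq:Expansion} now give $\int|u||h|\gtrsim\|\zeta\|_{H^1}^2\gtrsim\|h\|^2_{H^{-1}(\T)}$, provided $\int h=0$ in the constrained case. By Proposition \ref{Pr:Volume}, \eqref{Eq:S} holds locally and $m^*=\one_{\{u>0\}}$. In view of \eqref{Eq:Eta}, Theorem \ref{Th:FB} applies with $F=2\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Co:Other}, assuming Theorem \ref{Th:FB}]
(1) Compare $u$ with $u+v$ and with $u-v$, and add the two inequalities. Since $(u+v)_++(u-v)_+-2u_+=(|v|-|u|)_+$, we obtain $\int(f+g)(|v|-|u|)_+\le\int|\n v|^2$. Thus \eqref{Eq:S} holds locally and $|\{u=0\}|=0$. The Euler--Lagrange equation is then \eqref{Eq:FB} with $F=f+g$ and $G=-g$.

(2) Let $\lambda$ be the optimal eigenvalue. For admissible $m=m^*+h$ and $v\in H_0^1(\Omega)$,
\[0\le\int|\n(\phi+v)|^2-(\kappa m+\lambda)(\phi+v)^2\le C\int|\n v|^2-\kappa\int h\phi^2-2\kappa\int h\phi v.\]
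Taking $v=0$ gives $\one_{\{\phi>c\}}\le m^*\le\one_{\{\phi\ge c\}}$ for some $c>0$. Optimising in $v$ gives $\int|\phi^2-c^2||h|\gtrsim\|h\phi\|_{H^{-1}(\Omega)}^2$. As $\phi$ is positive and $\mathscr C^1$ in $\Omega$, this implies \eqref{Eq:TwoBalls}. We conclude by Proposition \ref{Pr:Volume} and Theorem \ref{Th:FB}, with $F=\kappa\phi$ and $G=\lambda\phi$.
\end{proof}

\part{Blow-up analysis near a cross}\label{Pa:Cross}

\section*{Plan of the part}
Section \ref{Se:Crosses} introduces the model solutions and the excess. Section \ref{Se:ND} bounds the excess from below, and Section \ref{Se:Mono} proves the monotonicity estimate. We work with frozen coefficients:
\begin{equation}\label{Eq:Frozen}
-\Delta u=\one_{\{u>0\}}+a+e,
\end{equation}
where $a$ is a constant, $|a|\le a_0$, and $e$ is a small function. Unless stated otherwise, constants depend only on $d$, $a_0$, $\Lambda$ and the constant $C_0$ of Definition \ref{De:Adm}.

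\section{Quadratic expansions and crosses}\label{Se:Crosses}
The three lemmas of this section are proved in Appendix \ref{Ap}. The first two adapt results of \cite{AW,ASW1,ASW2}.

\begin{lemma}\label{Le:Pi}
Assume that $u(0)=|\n u(0)|=0$ and that $|u-p_0|+|\Delta u|\le C_1$ in $\B_1$, for some $p_0\in\mathcal P$. Let $r\le1/2$.
\begin{enumerate}
\item If $1\le R\le1/(2r)$ and $p<\infty$, then $\|u_r-\Pi u_r\|_{W^{2,p}(\B_R)}\le C(p,R)C_1$. In particular $Yu_r$ is bounded in $\B_R$.
\item For $P\in\mathcal P$ we have $r\frac d{dr}\langle\Pi u_r,P\rangle=\int_{\B_1}P\Delta u_r$.
\item There are $c_d>0$ and $N_0=N_0(d,C_1)$ with the following property. Suppose that $-\Delta u=m+a+e$ in $\B_r$, with $\one_{\{u>0\}}\le m\le\one_{\{u\ge0\}}$ and $|e|\le c_d$. If $\|\Pi u_r\|\ge N_0$, then $-r\frac d{dr}\|\Pi u_r\|\ge c_d$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{Le:Model}
For each $|a|\le a_0$ there is a solution $w$ of $-\Delta w=\one_{\{w>0\}}+a$ in the unit disc, even in $y_1$ and in $y_2$, with $w(0)=0$. There are also $t_0,c_0>0$ and a function $M(t)$, $0<t\le t_0$, such that, uniformly in $a$:
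\begin{enumerate}
\item $M(t_0)\simeq1$ and $-tM'(t)\simeq1$;
\item $w_t-M(t)q$ is bounded in $W^{2,p}(\B_{100})$ for every $p<\infty$, and in $\mathscr C^{1,1}(\B_2\setminus\B_{1/2})$;
\item $Yw_t\to-c_0q$ in $H^1(\B_{100})$ as $t\to0$.
\end{enumerate}
\end{lemma}

We fix one such $w$ for each $a$, and regard it as a function on $\R^d$ that does not depend on $z$. A \emph{cross} is a function $\p=w_t\circ g$, where $t\le t_0$ and $g$ is an isometry of $\R^d$. Its \emph{amplitude} is $M=M(t)$ and its \emph{axis} is $g^{-1}(\{y=0\})$. It is \emph{centred} if the axis contains $0$. Coordinates in which $g$ is the identity are called \emph{adapted}. If $\p$ is centred and $tr\le t_0$, then $\p_r$ is a centred cross of amplitude $M+O(|\ln r|)$. Objects that we compare always share the same value of $a$.

\begin{lemma}\label{Le:Tangent}
Let $\p_n$ be centred crosses, written in adapted coordinates, with amplitudes $M_n\to\infty$. Let $\e_n>0$ be bounded, and let $\mathcal T=\operatorname{span}\{q,\,y_1y_2,\,y_iz_k\}\subset\mathcal P$.
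\begin{enumerate}
\item Let $\tilde\p_n$ be crosses whose axes meet $\overline{\B_1}$, with $\|\tilde\p_n-\p_n\|_{L^2(\B_1)}=O(\e_n)$. Then the two axes are $O(\e_n/M_n)$-close in $\B_4$. Along a subsequence, $(\tilde\p_n-\p_n)/\e_n\to P+\ell$ in $H^1(\B_4)$, where $P\in\mathcal T$ and $\ell$ is a linear function of $y$. If the $\tilde\p_n$ are centred, then $\ell=0$.
\item Every $P\in\mathcal T$ is such a limit, with centred $\tilde\p_n$.
\end{enumerate}
\end{lemma}

\begin{definition}\label{De:Adm}
Let $N=\|\Pi u\|$ and $R=\exp(N^{4/5})$. We call $u$ \emph{admissible, of size $N$,} if:
\begin{itemize}
\item $u$ solves \eqref{Eq:Frozen} in $\B_R$ with $|e|\le1/R$, and satisfies \eqref{Eq:S} in $\B_1$;
\item $u(0)=|\n u(0)|=0$, and $\|u_r-\Pi u_r\|_{\mathscr C^1(\B_8)}\le C_0$ for $r\le R/8$.
\end{itemize}
For a centred cross $\p$ we set, in adapted coordinates,
\[Z(u,\p)=\int_{\B_1}(u-\p)^2+|\n_z(u-\p)|^2,\qquad D(u,\p)=\int_{\B_4}|Y(u-\p)|^2.\]
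The \emph{excess} $Z(u)$ is the infimum of $Z(u,\p)$ over all centred crosses.
\end{definition}

Suppose that $u$ is admissible and that $Z(u,\p)\le2K$, where $K\ge1$. Set $U=u-\p$. Then $\|\Pi U\|\le C_K$, so $M\simeq N$ when $N$ is large. By Lemma \ref{Le:Pi}(2),
\begin{equation}\label{Eq:Growth}
\|U_r\|_{\mathscr C^1(\B_8)}\le C_K+C|\ln r|\qquad\text{for }r\le R/8.
\end{equation}

\section{Non-degeneracy of the excess}\label{Se:ND}

\begin{proposition}\label{Pr:ND}
Let $u$ be admissible, of size large in terms of $K$, and let $Z(u,\p)\le2K$. Then $Z(u,\p)\ge e^{-C\sqrt M}$.
\end{proposition}

We use the following consequence of \eqref{Eq:S}. It also holds for $d=2$, without the variable $z$.

\begin{lemma}\label{Le:Test}
If \eqref{Eq:S} holds in $\B_1$, then for small $\e>0$
\[\big|\{|u|\le2\e,\ s\le\e^{1/4},\ |z|\le1/4\}\big|\lesssim\e/|\ln\e|.\]
\end{lemma}

\begin{proof}
Let $\chi(s)$ equal $1$ for $s\le\e^{1/4}$ and $0$ for $s\ge1/2$, and be affine in $\ln s$ in between. Let $\zeta(z)$ be a cut-off function equal to $1$ for $|z|\le1/4$ and to $0$ for $|z|\ge1/2$. The function $v=3\e\chi\zeta$ satisfies $\int|\n v|^2\lesssim\e^2/|\ln\e|$, and $v-|u|\ge\e$ on the set in question.
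\end{proof}

\begin{proof}[Proof of Proposition \ref{Pr:ND}]
Let $\e=\sup_{\B_1}|U|+e^{-M}$, and suppose that $\e$ is small. Consider a circle $\{|y|=s\}$ with $\e^{1/2}\le s\le\e^{1/4}$. On this circle $\p$ has a zero, and $|\partial_\vartheta\p|\lesssim Ms^2$ because $|\ln\e|\le M$. Hence $\{|\p|\le\e\}$ has angular measure $\gtrsim\e/(Ms^2)$. Integrating in $s$, the set in Lemma \ref{Le:Test} has measure $\gtrsim\e|\ln\e|/M$. Therefore $|\ln\e|^2\lesssim M$. In all cases $\sup_{\B_1}|U|\ge e^{-C\sqrt M}$. Since $U$ is $C_K$-Lipschitz, we have $\int_{\B_1}U^2\ge c_K\sup_{\B_1}|U|^{d+2}$, and the result follows.
\end{proof}

\section{The monotonicity estimate}\label{Se:Mono}

\subsection{Main result}

\begin{theorem}\label{Th:Mono}
Let $K\ge1$, and let $T\geq1$ be an integer. Let $u$ be admissible, of size large in terms of $K$ and $T$, and let $\p$ be a centred cross with $Z(u,\p)\le2K$. Then
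\[\sum_{i=0}^TD(u_{2^i},\p_{2^i})\le CZ(u,\p),\qquad\max_{0\le i\le T}Z(u_{2^i},\p_{2^i})\le CT\,Z(u,\p),\]
where $C$ depends neither on $K$ nor on $T$.
\end{theorem}

We work in adapted coordinates and set $L=M^{3/4}$. A quantity is \emph{negligible} if it is $O(M^Ce^{-cL})$, where the constants may depend on $K$ and $T$. By Proposition \ref{Pr:ND}, negligible quantities are $o(Z(u,\p))$. We only use balls of radius between $1/8$ and $Ce^L$, so by \eqref{Eq:Growth} all terms containing $e$ are negligible. \emph{In this section, identities and inequalities are written up to negligible terms.}

\subsection{Two identities and two vector fields}
Set
\[h=\one_{\{u>0\}}-\one_{\{\p>0\}},\qquad A=hu=|h||u|,\qquad B=-h\p=|h||\p|.\]
Then $-\Delta U=h+e$ and $hU=|h||U|=A+B$. For a Lipschitz function $\psi$ with compact support, multiplying the equation by $\psi U$ gives
\begin{equation}\label{Eq:Outer}
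\int\psi|\n U|^2+U\n\psi\cdot\n U=\int\psi(A+B).
\end{equation}

Next, let $X$ be a Lipschitz vector field with compact support such that $X\cdot\n\p=\mu\p$, with $\mu$ bounded. Then $X$ is tangent to $\{\p=0\}$, so $\int_{\{\p>0\}}\dv(uX)=0$. Also $\int\dv(u_+X)=0$. Subtracting, $\int hX\cdot\n u=-\int A\dv X$. Therefore
\begin{equation}\label{Eq:Transport}
\int hX\cdot\n U=\int\mu B-A\dv X.
\end{equation}
Multiplying the equation by $X\cdot\n U$, we obtain the Pohozaev identity
\begin{equation}\label{Eq:Inner}
\int DX(\n U,\n U)-\tfrac12|\n U|^2\dv X+A\dv X-\mu B=0.
\end{equation}
We introduce
\[\sigma=\frac{2|\p|}{s|\n\p|},\qquad\fp=\sigma(A+B),\qquad\fe=|\n U|^2+A+B.\]

\begin{lemma}\label{Le:Fields}
On $\{s\le e^{2L}\}$ we have $\sigma\le2$ and $\sigma s^2\lesssim|\p|/M$. On this set there are Lipschitz vector fields $X_0,X_1$ of the $y$-plane such that
\begin{gather*}
X_0\cdot\n\p=2\p,\qquad|X_0-y|\lesssim s/M,\qquad|D(X_0-y)|\lesssim1/M,\\
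X_1\cdot\n\p=\Big(1+\frac\sigma8\Big)\p,\qquad|X_1|\lesssim\sigma s,\qquad\dv X_1=1-\frac\sigma8-\sigma^2+\frac{\sigma^3}2+O(1/M).
\end{gather*}
\end{lemma}

\begin{proof}
For $r\le e^{2L}$, the amplitude $M_r$ of $\p_r$ is at least $M/2$. By Lemma \ref{Le:Model},
\begin{equation}\label{Eq:Annulus}
\p_r/M_r=q+O(1/M)\quad\text{in }\mathscr C^{1,1}(\{1/2<s<2\}).
\end{equation}
This gives the bounds on $\sigma$. Since $Yq=0$, it also gives the properties of $X_0=y-(Y\p)\n\p/|\n\p|^2$.

Let $\Xi=\p\n\p/|\n\p|^2$ and $\tilde\sigma=2\p/(s|\n\p|)$. Then $\Xi\cdot\n\p=\p$ and $|\Xi|=\sigma s/2$. If $\p$ is replaced by $q$, then $\tilde\sigma=\cos2\vartheta$, and a direct computation gives
\[\dv\Xi=1-\sigma^2,\qquad\Xi\cdot\n\tilde\sigma=\tilde\sigma(1-\sigma^2),\qquad X_0\cdot\n\tilde\sigma=0.\]
By \eqref{Eq:Annulus}, these identities hold for $\p$ up to $O(1/M)$. Multiplying by the sign of $\p$, the last two also hold with $\sigma$ in place of $\tilde\sigma$. The field $X_1=(1-\frac\sigma4)\Xi+\frac{3\sigma}{16}X_0$ then has the required properties.
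\end{proof}

The density $A-B$ measures the failure of the equation for $U$ to be linear. It has no pointwise sign. The next lemma shows that it is positive on average, up to errors that we shall absorb.

\begin{lemma}\label{Le:Sign}
For every Lipschitz function $\psi\ge0$ with compact support,
\[\frac1{16}\int\psi\fp-\mathcal R\le\int\psi(A-B)\le C\int\psi\fp+\mathcal R,\qquad\text{where }\mathcal R=C\int\frac{\psi\fe}M+s|\n_y\psi|\,\fp.\]
\end{lemma}

\begin{proof}
Identity \eqref{Eq:Transport} with $X=\psi X_1$ reads
\[\int\psi(A-B)=\int\psi\Big((1-\dv X_1)A+\frac\sigma8B\Big)-\int\psi hX_1\cdot\n U-\int AX_1\cdot\n\psi.\]
The bracket lies between $\fp/8-CA/M$ and $C\fp+CA/M$. By Lemma \ref{Le:Fields}, $|h||X_1|^2\lesssim|h|\sigma^2s^2\lesssim\sigma B/M$. Hence $|hX_1\cdot\n U|\le\fp/16+C|\n U|^2/M$. Finally $|AX_1\cdot\n\psi|\lesssim s|\n_y\psi|\fp$.
\end{proof}

\subsection{Estimates at a single scale}
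Define
\[\sH(r)=\frac1{r^{d+4}}\int_{\B_r}U^2,\quad\sV(r)=\frac1{r^{d+2}}\int_{\B_r}|\n_zU|^2,\quad\sP(r)=\frac1{r^{d+2}}\int_{\B_r}\fp,\quad\sE(r)=\frac1{r^{d+2}}\int_{\B_r}\fe.\]
Thus $Z(u_r,\p_r)=\sH(r)+\sV(r)$. The next two lemmas hold for $1/8\le r\le Ce^L$. Their proofs use only \eqref{Eq:Growth} and \eqref{Eq:Annulus}, so by scaling it is enough to treat one value of $r$.

\begin{lemma}\label{Le:Circle}
For every $\psi\ge0$ that does not depend on $\vartheta$,
\begin{equation}\label{Eq:Off}
\int\psi s^2|h|\lesssim\frac1M\int\psi(|U|+s|\n U|),\qquad\int\psi s^2(A+B)\lesssim\frac1M\int\psi(U^2+s^2|\n U|^2).
\end{equation}
Moreover,
\begin{align}
r^{-d-4}\int_{\B_r}s^2\fe&\lesssim\sH(2r),\label{Eq:Cacc}\\
r^{-d-2}\int_{\B_r}|\n_\vartheta U|^2&\lesssim\sH(2r)+\sE(2r)/M.\label{Eq:Ang}
\end{align}
\end{lemma}

\begin{proof}
Fix $(s,z)$, and let $\nu=\int|h|\,d\vartheta$. By \eqref{Eq:Annulus}, the set $\{\vartheta:|\p|\le\tau\}$ has measure $\lesssim\tau/(Ms^2)$ for every $\tau>0$. Since $|\p|\le|U|$ where $h\ne0$, and since $|\p|\gtrsim\nu Ms^2$ on at least half of $\{h\neq0\}$, we get
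\begin{equation}\label{Eq:Nu}
\nu\lesssim\frac{\sup_\vartheta|U|}{Ms^2},\qquad\nu^2\lesssim\frac1{Ms^2}\int B\,d\vartheta.
\end{equation}
The first bound and the Sobolev inequality on the circle give \eqref{Eq:Off}.

Let $\chi$ be a radial cut-off function between $\B_1$ and $\B_2$. Identity \eqref{Eq:Outer} with $\psi=s^2\chi^2$ gives $\int s^2\chi^2\fe\lesssim\sH(2)+\int s^2\chi^2(A+B)$. By \eqref{Eq:Off}, this proves \eqref{Eq:Cacc}.

Let $U^\circ$ be $U$ minus its average in $\vartheta$. Multiplying the equation by $\chi^2U^\circ$ gives
\[\int\chi^2|\n U^\circ|^2\lesssim\sH(2)+\int\chi^2|h||U^\circ|.\]
By the second bound in \eqref{Eq:Nu},
\[\int|h||U^\circ|\,d\vartheta\le\nu\sup_\vartheta|U^\circ|\lesssim\Big(\frac1M\int B\,d\vartheta\Big)^{1/2}\Big(\int|\n_\vartheta U|^2d\vartheta\Big)^{1/2}.\]
Since $|\n_\vartheta U|\le|\n U^\circ|$, Young's inequality yields \eqref{Eq:Ang}.
\end{proof}

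\begin{lemma}\label{Le:Pohozaev}
We have
\begin{gather}
\sV(r)\lesssim(\sP+\sH+\sE/M)(8r),\qquad\sP(r)\lesssim(\sV+\sH+\sE/M)(8r),\label{Eq:VP}\\
\sE(r)\lesssim\big(L\,\sP+(\ln M)\,\sH+M^{-1/4}\sE\big)(64r).\label{Eq:Energy}
\end{gather}
\end{lemma}

\begin{proof}
Let $\zeta(z)$ be a cut-off function between $\{|z|\le1\}$ and $\{|z|\le2\}$, with $|\n\zeta|^2\lesssim\zeta$. Let $\omega(s)\ge0$ be Lipschitz and vanish for $s\ge2$. We apply \eqref{Eq:Inner} to $X=\omega\zeta X_0$, for which $\mu=2\omega\zeta$. This gives
\begin{multline}\label{Eq:Poho}
\int\omega\zeta|\n_zU|^2-\int s\omega'\zeta\Big(\frac12|\n U|^2+A-|\n_\vartheta U|^2-|\n_zU|^2\Big)\\
=2\int\omega\zeta(A-B)+I+O\Big(\frac{\|\omega\|_\infty+\|s\omega'\|_\infty}M\,\sE(3)\Big),
\end{multline}
where $I=\int\omega(y\cdot\n_yU)(\n\zeta\cdot\n_zU)$ satisfies
\[|I|\le\frac12\int\omega\zeta|\n_zU|^2+C\int_{\B_3}\omega s^2|\n U|^2.\]

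First take for $\omega$ a smooth cut-off function equal to $1$ on $[0,1]$. By \eqref{Eq:Cacc}, the last integral above and all terms containing $\omega'$ are $O(\sH(6))$. The same holds for the term $\int s|\n_y\psi|\fp$ of Lemma \ref{Le:Sign}, with $\psi=\omega\zeta$. The two inequalities of that lemma then give \eqref{Eq:VP} with $r=1$.

Next take $\omega=\min(L,\ln_+(2/s))$. Then $-s\omega'=1$ for $2e^{-L}<s<2$, and the contribution of $\{s\le2e^{-L}\}$ to $\sE(3)$ is negligible. Lemma \ref{Le:Sign} gives $\int\omega\zeta(A-B)\lesssim L\sP(3)+(L/M)\sE(3)$. Also $\omega s^2\lesssim s^2\ln M+1/M$. Hence \eqref{Eq:Poho} and \eqref{Eq:Cacc} yield
\[\int_{\B_1}|\n U|^2+A\lesssim L\sP(3)+(\ln M)\sH(6)+M^{-1/4}\sE(3)+\int_{\B_3}|\n_\vartheta U|^2+|\n_zU|^2.\]
The last integral is controlled by \eqref{Eq:Ang} and \eqref{Eq:VP}. Finally, \eqref{Eq:Outer} gives $\int_{\B_{1/2}}B\lesssim\int_{\B_1}|\n U|^2+U^2$. This proves \eqref{Eq:Energy} with $r=1/2$.
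\end{proof}

\subsection{Proof of Theorem \ref{Th:Mono}}
Set $\delta=1/T$, $Z=Z(u,\p)$ and $\rho=|x|$. A dot denotes $\rho\partial_\rho$.

\emph{Step 1: the weight.} Choose a smooth function $\lambda(\rho)$ such that
\[\lambda=\frac{2-d}2\quad\text{for }\rho\le\frac1{16},\qquad\lambda=2+\delta\Big(2-\frac{\ln\rho}L\Big)\quad\text{for }\frac18\le\rho\le2e^L,\]
with uniformly bounded derivatives in between. Set $\kappa=d-2+2\lambda$, and define $\psi(\rho)$ by $\psi(0)=1$ and $\dot\psi=-\kappa\psi$. For $1/8\le\rho\le e^L$ we have
\begin{equation}\label{Eq:Lambda}
\delta\le\lambda-2\le3\delta,\qquad\dot\lambda=-\delta/L,\qquad\ddot\lambda=0.
\end{equation}
For $\rho\simeq e^L$ we have $\psi\lesssim e^{-2\delta L}\rho^{-d-2}$. By \eqref{Eq:Growth}, cutting $\psi$ off between $e^L$ and $2e^L$ therefore produces only negligible terms. All integrals below are over $\B_{e^L}$. Set $W=\dot U-\lambda U$ and
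\[\mathbf W=\int_{\{\rho>1/8\}}\frac{\psi W^2}{\rho^2},\qquad\mathbf H=\int\frac{\psi U^2}{(1+\rho)^2},\qquad\mathbf P=\int\psi\fp,\qquad\mathbf E=\int\psi\fe.\]
Multiply \eqref{Eq:Energy} by $r^{d+2}\psi(r)$ and sum over dyadic $r\in[1,e^L]$. Since $d+2\le\kappa\le C$ for $\rho\ge1/8$, the sums are comparable with the integrals just defined. For large $M$ the last term is absorbed, and we get
\begin{equation}\label{Eq:Ebold}
\mathbf E\lesssim L\,\mathbf P+(\ln M)\,\mathbf H.
\end{equation}

\emph{Step 2: the weighted identity.} Apply \eqref{Eq:Inner} to $X=\psi\,(X_0,z)$, for which $\mu=2\psi$. We obtain
\[\int\psi\Big(\lambda|\n U|^2-\kappa\rho^{-2}\dot U^2+(2-2\lambda)A-2B\Big)=O(\mathbf E/M).\]
We eliminate $|\n U|^2$ by means of \eqref{Eq:Outer}, with $\lambda\psi$ in place of $\psi$:
\[\int\frac\psi{\rho^2}\Big(\kappa\dot U^2+(\dot\lambda-\kappa\lambda)U\dot U\Big)+\int(\lambda-2)\psi(A-B)=O(\mathbf E/M).\]
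The first bracket equals $\kappa W^2+(\kappa\lambda+\dot\lambda)UW+\lambda\dot\lambda U^2$. Moreover $2\psi\rho^{d-2}UW=\rho\partial_\rho(\psi\rho^{d-2}U^2)$. Integrating by parts in $\ln\rho$, and using $\dot\kappa=2\dot\lambda$, we find
\begin{equation}\label{Eq:Weiss}
\int\frac\psi{\rho^2}\Big(\kappa W^2-\frac{\kappa\dot\lambda+\ddot\lambda}2U^2\Big)+\int(\lambda-2)\psi(A-B)=O(\mathbf E/M).
\end{equation}

\emph{Step 3: absorbing the errors.} By \eqref{Eq:Cacc} and \eqref{Eq:VP},
\begin{equation}\label{Eq:Core}
\int_{\B_{1/8}}U^2+\dot U^2+\fp\lesssim Z+\mathbf E/M.
\end{equation}
The first integrand in \eqref{Eq:Weiss} vanishes in $\B_{1/16}$, so \eqref{Eq:Core} controls its integral over $\B_{1/8}$. For the second integral, we apply Lemma \ref{Le:Sign} to $(\lambda-2)_+\psi$ and to $(\lambda-2)_-\psi$. The latter is supported in $\overline{\B_{1/8}}$. We have $s|\n_y((\lambda-2)\psi)|\lesssim\psi s^2/(1+\rho)^2$, so \eqref{Eq:Off} shows that $\mathcal R\lesssim(\mathbf E+\mathbf H)/M$ in both cases. With \eqref{Eq:Lambda} and then \eqref{Eq:Ebold}, we arrive at
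\[\mathbf W+\delta\mathbf P+\frac\delta L\mathbf H\lesssim Z+\frac{\mathbf E+\mathbf H}M\lesssim Z+M^{-1/4}\mathbf P+\frac{\ln M}M\mathbf H.\]
Recall that $L=M^{3/4}$. If $M$ is large in terms of $T$, the last two terms are absorbed. Hence
\begin{equation}\label{Eq:Final}
\mathbf W+\delta\mathbf P+\mathbf E/M\lesssim Z.
\end{equation}

\emph{Step 4: conclusion.} Let $\gamma(\rho)=\exp\int_1^\rho\lambda(r)\,dr/r$. Since $\delta T=1$, we have $\psi\simeq\rho^{-d-2}$ and $\gamma\simeq\rho^2$ for $1/8\le\rho\le2^{T+3}$. We integrate $\rho\partial_\rho(U/\gamma)=W/\gamma$ along rays and use the Cauchy--Schwarz inequality. This gives
\[\sH(r)\lesssim\sH(1)+T\mathbf W\lesssim TZ\qquad\text{for }1\le r\le2^{T+3}.\]
By \eqref{Eq:VP} and \eqref{Eq:Final}, we also have $\sV(r)\lesssim TZ$ for $1\le r\le2^T$. This proves the second estimate. Finally $YU=W+(\lambda-2)U$. Using \eqref{Eq:Core} in $\B_{1/8}$, we conclude that
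\[\sum_{i=0}^TD(u_{2^i},\p_{2^i})\lesssim Z+\mathbf W+\delta^2\sum_{i=0}^{T+2}\sH(2^i)\lesssim Z.\]
This completes the proof.\qed

\part{The size of the singular set}\label{Pa:Sing}

\section*{Plan of the part}
Section \ref{Se:Split} shows that almost homogeneous singular points cannot span $d-2$ directions. Section \ref{Se:Count} counts the other scales and proves Theorem \ref{Th:FB}. Section \ref{Se:Sharp} contains the example.

\section{Cone splitting}\label{Se:Split}
Let $d\ge3$. We call $x_0,\dots,x_{d-2}$ \emph{$\tau$-independent} if their mutual distances are at most $1$ and they span a simplex of $(d-2)$-volume at least $\tau$. Given such points, we write $u^i=u(x_i+\cdot)$ and $Y_i=(x-x_i)\cdot\n-2$.

\begin{proposition}\label{Pr:Split}
Let $\tau>0$, and let $x_0,\dots,x_{d-2}$ be $\tau$-independent.
\begin{enumerate}
\item For every $C_2$ there is $\delta_1=\delta_1(\tau,C_2)>0$ with the following property. If $\|u^0\|_{\mathscr C^{1,1/2}(\B_5)}\le C_2$ and $u^0$ satisfies \eqref{Eq:S} in $\B_1$, then $\int_{\B_4}|Yu^i|^2>\delta_1$ for some $i$.
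\item For every $K$ there is $\delta_2=\delta_2(\tau,K)>0$ with the following property. Suppose that each $u^i$ is admissible, of size large in terms of $\tau$ and $K$, with $Z(u^i)\le K$. Let $\p^i$ be centred crosses with $Z(u^i,\p^i)\le2Z(u^i)$. Then $D(u^i,\p^i)>\delta_2Z(u^i)$ for some $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases we argue by contradiction along a sequence, whose index we omit. We may assume that $x_0=0$ and that the points $x_i$ converge.

(1) A $\mathscr C^1$ limit $u_\infty$ satisfies \eqref{Eq:S} in $\B_1$, and $Y_iu_\infty=0$ in $\B_3$ for all $i$. Since $Y_0-Y_i=x_i\cdot\n$, it is $2$-homogeneous and invariant in $d-2$ directions. In suitable coordinates $|u_\infty|\le Cs^2$. The set in Lemma \ref{Le:Test} then has measure $\gtrsim\e$, a contradiction.

(2) We label the points so that $\e^2:=Z(u^0)=\max_iZ(u^i)$. The sizes tend to infinity and $D(u^i,\p^i)=o(\e^2)$. We use coordinates adapted to $\p=\p^0$, and set
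\[\tilde\p^i=\p^i(\cdot-x_i),\qquad v=(u-\p)/\e.\]

\emph{Step 1: derivatives along the axis.} Integrating along rays from $x_i$ gives $\|u-\tilde\p^i\|_{L^2(\B_4(x_i))}\lesssim\e$. Thus $v$ has a weak limit $v_\infty$ in $L^2(\B_4)$, and $\|\tilde\p^i-\p\|_{L^2(\B_1)}\lesssim\e$. By Lemma \ref{Le:Tangent}, $x_i$ is at distance $O(\e/M)$ from the axis of $\p$, and $(\tilde\p^i-\p)/\e\to P_i+\ell_i$ in $H^1(\B_4)$. As $Y_i(u-\tilde\p^i)=o(\e)$ in $L^2(\B_3)$, we deduce that
\[Yv\to0,\qquad Y_iv\to Y_i(P_i+\ell_i)\qquad\text{in }L^2(\B_3).\]
The limit of $x_i$ lies on the axis, so $Y_i(P_i+\ell_i)$ is a linear function of $y$. By \eqref{Eq:Growth}, $|\n v|\le C_K/\e$ in $\B_3$. The $y$-component of $x_i$ therefore contributes $O(1/M)$ to $x_i\cdot\n v=Yv-Y_iv$. By independence of the points, there is a matrix $\mathsf C$ such that
\[\n_zv\to\mathsf Cy\qquad\text{strongly in }L^2(\B_3).\]

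\emph{Step 2: identification of the limit.} By \eqref{Eq:Cacc}, $v$ is bounded in $H^1(\B_2\cap\{s>s_1\})$ for every $s_1>0$. On these sets $v\to v_\infty$ in $L^2$, and $\Delta v\to0$ in $L^1$ by \eqref{Eq:Off} and Proposition \ref{Pr:ND}. Hence $v_\infty-z\cdot\mathsf Cy$ depends only on $y$, is $2$-homogeneous, and is harmonic for $y\ne0$. It is therefore a combination of $q$ and $y_1y_2$. Thus $v_\infty\in\mathcal T$.

\emph{Step 3: no concentration on the axis.} Let $\tilde v=v-v_\infty$. Then $y\cdot\n_y\tilde v-2\tilde v=Y\tilde v-z\cdot\n_z\tilde v\to0$ in $L^2(\B_2)$. Let $\chi(s)$ be a cut-off function equal to $1$ near $0$ and supported in $[0,1/2]$. We have
\[\int_{\{|z|<1\}}(y\cdot\n_y\tilde v-2\tilde v)\tilde v\chi=-\int_{\{|z|<1\}}\Big(3\chi+\frac{s\chi'}2\Big)\tilde v^2.\]
The left-hand side and the term containing $\chi'$ tend to $0$. So $v\to v_\infty$ in $L^2(\B_1)$.

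\emph{Step 4: a better cross.} Lemma \ref{Le:Tangent}(2) provides centred crosses $\hat\p$ with $(\hat\p-\p)/\e\to v_\infty$ in $H^1(\B_4)$. By Steps 1 and 3, $u-\hat\p$ and $\n_z(u-\hat\p)$ are $o(\e)$ in $L^2(\B_1)$. The axis of $\hat\p$ is tilted by $O(\e/M)$, and $\n(u-\hat\p)$ is bounded. Hence $Z(u,\hat\p)=o(\e^2)$. This contradicts $Z(u)=\e^2$.
\end{proof}

\section{Regularity of the free boundary: proof of Theorem \ref{Th:FB}}\label{Se:Count}
The statement is local. After a rescaling, we may assume that \eqref{Eq:FB} and \eqref{Eq:S} hold in $\B_2$, and that $u$, $F$, $1/F$ and $G$ belong to $\mathscr C^{0,\alpha}(\overline{\B_2})$. Let $\Sigma=\Sigma(u)\cap\B_1$. We first treat the case $d\geq3$.

\subsection{Good and bad scales}
Fix $\gamma\in(0,1/4)$. Let $n$ be a large integer and $k_0=\lceil2\gamma n\rceil$. We split $\Sigma$ into at most $C2^{dk_0}$ pieces of diameter at most $2^{-k_0}$, and work on one piece $\Sigma'$. Pick $x'\in\Sigma'$ and divide $u$ by $F(x')$. Then \eqref{Eq:Frozen} holds with $a=G(x')/F(x')$, and $|e|\lesssim2^{-\alpha\gamma n}$ within distance $2^{-\gamma n}$ of $\Sigma'$.

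For $x\in\Sigma'$ and $k_0\le k\le n$, set
\[u^{x,k}=4^ku(x+2^{-k}\cdot),\qquad N_k=\|\Pi u^{x,k}\|,\qquad Z_k=Z(u^{x,k}).\]
By Lemma \ref{Le:Pi}, $N_k\lesssim n$. Hence all the functions $u^{x,k}$ are admissible when $n$ is large, with constants $a_0,\Lambda,C_0$ independent of $n$ and $\Sigma'$.

Let $K,N_1,\delta_1,\delta_2$ be parameters, with $\delta_2<1$. When $N_k\ge N_1$ and $Z_k\le K$, we choose a centred cross $\p_k$ with $Z(u^{x,k},\p_k)\le2Z_k$, and we set $D_k=D(u^{x,k},\p_k)$. We say that $k$ is \emph{bad} for $x$ in the following two cases:
\begin{itemize}
\item[(I)] $N_k<N_1$ and $\int_{\B_4}|Yu^{x,k}|^2>\delta_1$;
\item[(II)] $N_k\ge N_1$, $Z_k\le K$ and $D_k>\delta_2Z_k$.
\end{itemize}
Otherwise $k$ is \emph{good} for $x$.

\begin{proposition}\label{Pr:Scales}
Let $\varrho,\beta\in(0,1)$. The parameters can be chosen so that the following holds for all large $n$.
\begin{enumerate}
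\item Let $S\subset\Sigma'$ have diameter at most $2^{-k}$, and suppose that $k$ is good for all its points. Then $S$ lies within distance $\varrho2^{-k}$ of the union of three affine $(d-3)$-planes.
\item Every $x\in\Sigma'$ has at most $\beta n$ bad scales.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose, in this order, $K$, $\delta_2$, an integer $T$, $N_1$ and $\delta_1$.

\emph{Proof of (1).} We rescale by $2^k$, and divide $S$ into three subsets according to whether $N_k<N_1$, or $N_k\ge N_1$ and $Z_k\le K$, or $N_k\ge N_1$ and $Z_k>K$.

Let $x$ belong to the third subset, and let $\mu_3$ be the third largest modulus of an eigenvalue of $D^2\Pi u^{x,k}$. Up to a rotation, $\Pi u^{x,k}$ is within $C\mu_3$ of a positive multiple of $q$. If $\mu_3\le\sqrt K$ and $N_1$ is large, this multiple is the amplitude of a cross, and so $Z_k\lesssim1+\mu_3^2$. For large $K$ it follows that $\mu_3\gtrsim\sqrt K$. On the other hand $|\n\Pi u^{x,k}|\le C_0$ at every point of $\Sigma(u^{x,k})\cap\overline{\B_1}$. These points thus lie within $CK^{-1/2}$ of a $(d-3)$-plane. We fix $K$ so that $CK^{-1/2}\le\varrho$.

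A set of diameter at most $1$ that is not within $\varrho$ of any $(d-3)$-plane contains $\tau$-independent points, for some $\tau=\tau(\varrho)$. For the second subset, Proposition \ref{Pr:Split}(2) excludes this with $\delta_2=\delta_2(\tau,K)$, as soon as $N_1$ is large. For the first subset, Lemma \ref{Le:Pi}(1) and Proposition \ref{Pr:Split}(1) exclude it with $\delta_1$ depending on $\tau$ and $N_1$.

\emph{Proof of (2): scales of type (I).} By Lemma \ref{Le:Pi}(3), there is $k_1\in[k_0,n+1]$ such that $N_k<N_1$ exactly when $k<k_1$. Translate $x$ to $0$, and consider the Weiss functional \cite{We,MW}
\[\Psi(r)=\int_{\B_1}\big(|\n u_r|^2-2(u_r)_+-2au_r\big)-2\int_{\partial\B_1}u_r^2.\]
It satisfies $r\Psi'(r)=2\int_{\partial\B_1}|Yu_r|^2+2\int_{\B_1}e(r\,\cdot)Yu_r$. For $2^{-k_1}\le r\le2^{-k_0}$ and $k_1>k_0$, we have $|\Psi|\le C(N_1)$. Moreover $Yu_r$ is bounded at all scales, so the last term contributes $O(n2^{-\alpha\gamma n})$ in total. It follows that $\sum_{k_0\leq k<k_1}\int_{\B_4}|Yu^{x,k}|^2\le C(N_1)$. There are therefore at most $C(N_1)/\delta_1$ scales of type (I).

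\emph{Proof of (2): scales of type (II).} Let $\hat Z_k=\min(Z_k,K)$. We claim that, if $N_1$ is large in terms of $K$ and $T$, then
\begin{gather}
\hat Z_i\le CT\hat Z_k\qquad\text{for }k_1\le i\le k\le\min(i+T,n),\label{Eq:Slow}\\
\sum_{\substack{\max(k_1,k-T)\le i\le k\\ Z_i\le K}}D_i\le CZ_k\qquad\text{if }k\ge k_1\text{ and }Z_k\le K.\label{Eq:Sum}
\end{gather}
Inequality \eqref{Eq:Slow} is trivial if $Z_k>K$, and follows from Theorem \ref{Th:Mono} otherwise. The same theorem gives \eqref{Eq:Sum} with $\p_i$ replaced by $\p_i'=(\p_k)_{2^{k-i}}$. Both $\p_i$ and $\p_i'$ are centred, and both are within $C\sqrt{TZ_k}$ of $u^{x,i}$ in $L^2(\B_1)$. Since $Y$ vanishes on $\mathcal T$, Lemma \ref{Le:Tangent}(1) gives $\int_{\B_4}|Y(\p_i-\p_i')|^2\le Z_k/T$ for large $N_1$. This proves \eqref{Eq:Sum}.

Consider an interval $[k',k'']\subset[k_1,n]$ of length at most $T$. Let $i_1<\dots<i_b$ be its bad scales, and set $S_l=D_{i_1}+\dots+D_{i_l}$. By \eqref{Eq:Sum},
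\[S_l\le CZ_{i_l}\le\frac C{\delta_2}(S_l-S_{l-1}).\]
Hence $S_l\ge(1+c\delta_2)S_{l-1}$, and $Z_{i_b}\gtrsim\delta_2(1+c\delta_2)^bZ_{i_1}$. Using \eqref{Eq:Slow} at both ends of the interval, we obtain
\[\hat Z_{k''}\ge c\,\delta_2T^{-2}(1+c\delta_2)^b\,\hat Z_{k'}.\]
This also holds when $b=0$. We multiply these inequalities over at most $n/T+1$ consecutive intervals covering $[k_1,n]$. We have $\hat Z_n\le K$, and $\hat Z_{k_1}\ge e^{-C\sqrt n}$ by Proposition \ref{Pr:ND}. The number of scales of type (II) is therefore at most
\[\frac C{\delta_2}\Big(\ln K+\sqrt n+\Big(\frac nT+1\Big)\ln\frac{CT^2}{\delta_2}\Big).\]
Since $C$ does not depend on $T$, we can fix $T$ so that this is at most $\beta n/2$ for large $n$.
\end{proof}

\subsection{The covering argument}
Let $l$ be a large integer. We apply Proposition \ref{Pr:Scales} with $\varrho=2^{-l}$ and $\beta=\gamma/l$. We sort the points of $\Sigma'$ according to which of the scales $k_0,k_0+l,k_0+2l,\ldots\le n$ are bad for them. This gives at most $2^{n/l+1}$ classes.

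Within one class, a set of diameter at most $2^{-k}$ can be split into sets of diameter at most $2^{-k-l}$. The number needed is at most $C\varrho^{3-d}$ if $k$ is good, and at most $C\varrho^{-d}$ if $k$ is bad, with $C=C(d)$. So $\Sigma'$ is covered by at most
\[(2C\varrho^{3-d})^{n/l+1}\varrho^{-3\beta n}\le C(l)\,(2C)^{n/l}\,2^{(d-3+3\gamma)n}\]
sets of diameter at most $2^{-n}$. Fix $l$ so that $(2C)^{1/l}\le2^\gamma$, and sum over the pieces $\Sigma'$. For all large $n$, the set $\Sigma$ is covered by $C(\gamma)2^{(d-3+(2d+4)\gamma)n}$ sets of diameter at most $2^{-n}$. As $\gamma$ is arbitrary, its upper Minkowski dimension is at most $d-3$.

\subsection{The two-dimensional case}
Let $d=2$ and suppose that $0\in\Sigma$. If $\Pi u_r$ stays bounded as $r\to0$, then $|u|\lesssim s^2$. Otherwise $\|\Pi u_r\|\to\infty$, by Lemma \ref{Le:Pi}(3) applied to $u/F(0)$. Then $u$ has a zero on every small circle $\{|y|=s\}$, and $|\partial_\vartheta u|\lesssim s^2|\ln s|$. In both cases the set in Lemma \ref{Le:Test} has measure $\gtrsim\e$; in the second case, integrate over $\e^{1/2}\le s\le\e^{1/4}$. This contradicts that lemma, so $\Sigma=\emptyset$.

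\subsection{The regular part and the perimeter}
We use the following fact \cite[Main Lemma]{MOV}.
\begin{itemize}
\item[(N)] Let $O$ be a bounded $\mathscr C^{1,\alpha}$ domain and $f\in\mathscr C^{0,\alpha}(\overline O)$. The second derivatives of the Newtonian potential of $f\one_O$ are bounded and $\alpha$-H\"older continuous on each side of $\partial O$. The bounds depend only on $\|f\|_{\mathscr C^{0,\alpha}}$ and on the $\mathscr C^{1,\alpha}$ character of $O$.
\end{itemize}
Near a point of $\Gamma=\{u=0\}\setminus\Sigma(u)$, the set $\{u>0\}$ is a $\mathscr C^{1,\alpha}$ domain. By (N) and Schauder estimates, $u$ is $\mathscr C^{2,\alpha}$ in $\{u>0\}$ up to $\Gamma$. Hence $\Gamma$ is $\mathscr C^{2,\alpha}$. Finally, divide \eqref{Eq:Sublevel} by $t$ and let $t\to0$. By the coarea formula near compact subsets of $\Gamma$, we get $\int_{\Gamma\cap\B_1}|\n u|^{-1}d\mathscr H^{d-1}<\infty$. Since $\n u$ is bounded and $\mathscr H^{d-1}(\Sigma)=0$, we conclude that $\mathscr H^{d-1}(\{u=0\}\cap\B_1)<\infty$. The proof of Theorem \ref{Th:FB} is complete.\qed

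\section{A singular optimal set: proof of Theorem \ref{Th:Sharp}}\label{Se:Sharp}
We work on $\mathbb T_R=(\R/R\Z)^d$, where $R$ is a large multiple of $2\pi$, and we set $\e=R^{-2}$. Constants do not depend on $R$. Let
\[b=\frac32-\cos x_1-\cos x_2+\frac12\cos2x_3,\qquad q_3=\frac{x_1^2+x_2^2}2-x_3^2,\qquad f=(-\Delta+5)(2+b).\]
Then $f\ge1$ and $b=q_3+O(|x|^4)$. The critical zeros of $b$ in $\R^3$ are exactly the points of the lattice $\mathcal Z=2\pi\Z\times2\pi\Z\times\pi\Z$. For $0\le m\le1$, define $\Theta_m$, $p_m$, $\eta_m$ and $J_0$ by
\[(-\Delta+5-\e m)\Theta_m=5,\qquad(-\Delta+5-\e m)p_m=f,\qquad\eta_m=p_m\Theta_m,\qquad J_0(m)=\int f\Theta_m.\]

\emph{Step 1: a symmetric critical point.} Consider the controls that depend only on $(x_1,x_2,x_3)$, are $\mathcal Z$-periodic, are even in each variable, and are symmetric in $(x_1,x_2)$. They form a convex, weak-$*$ compact set. On this set, $m\mapsto\eta_m$ is continuous for the uniform norm. The Kakutani--Fan--Glicksberg theorem gives such a control $m^*$ with
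\[\one_{\{u>0\}}\le m^*\le\one_{\{u\ge0\}},\qquad u=\eta_{m^*}-c_1,\qquad c_1=\eta_{m^*}(0).\]
We drop the index $m^*$. Write $\Theta=1+\e\Theta_1$ and $p=2+b+\e p_1$. Then $(-\Delta+5)\Theta_1=m^*\Theta$ and $(-\Delta+5)p_1=m^*p$, so $\Theta_1$ and $p_1$ are bounded in $\mathscr C^{1,1/2}$. It follows that $c_1=2+O(\e)$ and $u=b+\e u_1$, where $u_1$ is bounded in $\mathscr C^{1,1/2}$ and
\[-\Delta u_1=2\eta m^*+G,\qquad\|G\|_{\mathscr C^{0,1/2}}\lesssim1.\]

\emph{Step 2: the singularity.} We work in $\R^3$. By symmetry, $\n u_1(0)=0$ and $\Pi(u_1)_r=\beta(r)q_3$ for some function $\beta$. Lemma \ref{Le:Pi} gives
\begin{gather*}
u_r=(1+\e\beta(r))q_3+O(\e+r^2)\quad\text{in }\mathscr C^1(\B_2),\\
-r\beta'(r)\|q_3\|^2=2c_1\int_{\B_1}q_3\,m^*(r\,\cdot)+O(r^{1/2}).
\end{gather*}
As long as $1+\e\beta(r)\ge1/2$, the integral is at least $\int_{\B_1}(q_3)_+-C(\e+r^2)$. Choose $r_0$ small, and then $\e$ small. Since $\beta(r_0)$ is bounded independently of $\e$, a continuity argument shows that $1+\e\beta(r)\ge1/2$ and $-r\beta'(r)\gtrsim1$ for all $r\le r_0$. Hence $\beta(r)\to+\infty$, and $u_r/(1+\e\beta(r))\to q_3$. The blow-up of $\{u>0\}$ at each point of $\{x_1=x_2=x_3=0\}$ is thus $\{q_3>0\}$.

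\emph{Step 3: a global form of \eqref{Eq:S}.} Let $\varrho$ be the distance to $\mathcal Z$ in $\R^3$. Every $x\notin\mathcal Z$ is the centre of a cube of side $\simeq\varrho(x)$, on which $\varrho\simeq\varrho(x)$ and either $|u|\gtrsim\varrho^2$ or $|\partial_iu|\gtrsim\varrho$ for one fixed $i$. This follows from Step 2 if $\varrho(x)\le r_0$, and from $u=b+\e u_1$ otherwise.

In the first case, $(|v|-|u|)_+\lesssim v^2/\varrho^2$. In the second case, on each segment $I$ of the cube in the direction $i$,
\[\int_I(|v|-|u|)_+\lesssim\frac{\sup_Iv^2}{\varrho(x)}\lesssim\int_I|\partial_iv|^2+\frac{v^2}{\varrho^2}.\]
We sum over a Besicovitch covering, and use the three-dimensional Hardy inequality near each point of $\mathcal Z$. Integrating in the remaining variables, we obtain
\[\int_{\mathbb T_R}(|v|-|u|)_+\le C\|v\|^2_{H^1(\mathbb T_R)}\qquad\text{for all }v\in H^1(\mathbb T_R).\]
In particular $m^*=\one_{\{u>0\}}$. If $|h|\le1$, we deduce that $\int hv\le\int|u||h|+C\|v\|_{H^1}^2$ for all $v$. Hence $\|h\|^2_{H^{-1}}\le4C\int|u||h|$.

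\emph{Step 4: global optimality.} Let $m=m^*+h$ with $0\le m\le1$. We have $(-\Delta+5-\e m)(\Theta_m-\Theta)=\e h\Theta$, so $\|\Theta_m-\Theta\|_{H^1}\lesssim\e\|h\|_{H^{-1}}$. Also $J_0(m)-J_0(m^*)=\e\int hp\Theta_m$. Therefore
\[J_0(m)-J_0(m^*)-\e c_1\int h=-\e\int|u||h|+\e\int hp(\Theta_m-\Theta)\le-\e(1-C\e)\int|u||h|.\]
For small $\e$, $m^*$ is thus the unique maximiser of $J_0(m)-\e c_1\int m$.

\emph{Step 5: the data.} Rescale to the unit torus. Then $\ln\Theta_m$ solves \eqref{Eq:State} with $Q_0(\theta)=5R^2(e^{-\theta}-1)$ in place of $Q$, and $J_0$ corresponds to $j(x,\theta)=f(Rx)e^\theta$. It remains to correct the behaviour of $Q_0$ at $-\infty$.

By the strong maximum principle, $\theta_1:=\min\ln\Theta>0$, so $Q_0(\theta_1)<0$. Choose a smooth function $0<\chi\le1$, equal to $1$ on $[\theta_1,\infty)$, such that $\int_{-\infty}^{\theta_1}\chi Q_0'=Q_0(\theta_1)$. Set $Q(\theta)=\int_{-\infty}^\theta\chi Q_0'$. Then $(Q,j)$ satisfies $(H_1)$--$(H_3)$, and $Q\le Q_0$ with equality on $[\theta_1,\infty)$.

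For these data, $e^{\theta_m}$ is a subsolution of the linear equation for $\Theta_m$. Hence $e^{\theta_m}\le\Theta_m$, with equality for $m=m^*$. By Step 4, $m^*$ is the unique solution of \eqref{Eq:Pp} with $c=\e c_1$. It is then also the unique solution of \eqref{Eq:Pc} with $m_0=\int_\T m^*$.\qed

\appendix
\part*{Appendix}
\section{Proofs of the preparatory lemmas}\label{Ap}

\subsection{Proof of Lemma \ref{Le:Pi}}
(1) We may assume that $p_0=0$. By Calder\'on--Zygmund theory, $D^2u$ is bounded in $\mathrm{BMO}(\B_{3/4})$. By the John--Nirenberg inequality, $D^2u_r$ is within $C(p,R)C_1$ of a constant matrix in $L^p(\B_R)$. This matrix can be taken traceless, since $|\Delta u|\le C_1$. For $p>d$, the conditions $u_r(0)=|\n u_r(0)|=0$ and Morrey's inequality give $P\in\mathcal P$ with $\|u_r-P\|_{W^{2,p}(\B_R)}\lesssim C_1$. Then $\|\Pi u_r-P\|\lesssim C_1$ as well.

(2) By Green's formula, $\int_{\partial\B_1}PYu_r=\int_{\partial\B_1}(P\partial_\nu u_r-u_r\partial_\nu P)=\int_{\B_1}P\Delta u_r$.

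(3) Let $N=\|\Pi u_r\|$ and $P=\Pi u_r/N$. By (1), $m(r\,\cdot)=\one_{\{P>0\}}$ on $\B_1\cap\{|P|>CC_1/N\}$. Since $\int_{\B_1}P=0$, (2) gives
\[-r\frac{dN}{dr}\ge\int_{\B_1}P_+-C\Big(\frac{C_1}N+\|e\|_{L^\infty(\B_r)}\Big).\]
The integral is bounded below by a positive dimensional constant.\qed

\subsection{Proof of Lemma \ref{Le:Model}}
Let $0\le m\le1$ be even in $y_1$ and in $y_2$. Let $v_m\in H^1_0(\B_1)$ solve $-\Delta v_m=m+a$, and set $w^m=\bar Mq+v_m-v_m(0)$, where $\bar M$ is a large constant. The map $m\mapsto w^m$ is continuous from the weak-$*$ topology to the uniform one. The Kakutani--Fan--Glicksberg theorem gives $m$ such that $w=w^m$ satisfies $\one_{\{w>0\}}\le m\le\one_{\{w\ge0\}}$.

By symmetry, $\n w(0)=0$ and $\Pi w_t=M(t)q$ for some function $M$. Lemma \ref{Le:Pi} applies with $p_0=\bar Mq$ and with $C_1$ independent of $\bar M$. Take $t_0=1/200$ and $\bar M$ large. We obtain (1), and the $W^{2,p}$ bound on $R_t=w_t-M(t)q$. In $\B_4\setminus\B_{1/4}$, the function $w_t/M(t)$ is close to $q$ in $\mathscr C^{1,1/2}$. Its zero set there consists of four uniformly $\mathscr C^{1,1/2}$ arcs. Thus $m=\one_{\{w>0\}}$ a.e., and (N) gives the $\mathscr C^{1,1}$ bound in (2).

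For (3), Lemma \ref{Le:Pi} gives $|R_t|+|y||\n R_t|\lesssim|y|^2(1+|\ln|y||)$ for $|y|\le t_0/t$. Take any sequence along which $t\to0$ and $a$ converges. Then $-\Delta R_t\to\one_{\{q>0\}}+a$ in $L^p_{\rm loc}(\R^2)$, so a subsequence of $R_t$ converges in $W^{2,p}_{\rm loc}(\R^2)$ to some $R_0$. Since $\Delta R_0$ is $0$-homogeneous, $YR_0$ is harmonic. By its growth and its symmetry, $YR_0$ is a multiple of $q$. Finally $\langle YR_0,q\rangle=\int_{\B_1}q\Delta R_0=-\int_{\B_1}q_+$. As $Yw_t=YR_t$, this proves (3).\qed

\subsection{Proof of Lemma \ref{Le:Tangent}}
We omit the index $n$. Write $\p=w_t$ and $\tilde\p=w_{\tilde t}\circ g$, with $g(0)$ bounded, and let $\tilde M=M(\tilde t)$. By Lemma \ref{Le:Model}(2), the polynomial $\tilde Mq\circ g-Mq$ is bounded. Comparing the norms of the Hessians gives $\tilde M-M=O(1)$. Hence $\xi:=\|q\circ g-q\|_{L^2(\B_1)}=O(1/M)$.

Both $q$ and $w_{\tilde t}$ are invariant under the reflections $y_i\mapsto-y_i$ and under isometries in $z$. The non-zero eigenvalues of $D^2q$ are simple. After composing $g$ with one of these symmetries, we may therefore assume that $|g-\mathrm{id}|\lesssim\xi$ on $\B_4$, and that $g$ is linear if $\tilde\p$ is centred. Then $q\circ g-q=P'+O(\xi^2)$, where $P'\in\operatorname{span}\{y_1y_2,y_iz_k,y_i\}$ has norm $\simeq\xi$. If $g$ is linear, $P'$ has no linear part.

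Since $w_{\tilde t}-\tilde Mq$ is bounded in $W^{2,2}$, we have $w_{\tilde t}\circ g-w_{\tilde t}=\tilde MP'+O(\xi)$ in $H^1(\B_4)$. Set $\tau=\ln(\tilde t/t)$. By Lemma \ref{Le:Model}(3), $w_{\tilde t}-w_t=\int_t^{\tilde t}Yw_r\,dr/r=-c_0\tau q+o(|\tau|)$. Altogether,
\[\tilde\p-\p=\tilde MP'-c_0\tau q+o(M\xi+|\tau|)\qquad\text{in }H^1(\B_4).\]
The polynomial $q$ does not belong to $\operatorname{span}\{y_1y_2,y_iz_k,y_i\}$. Hence $M\xi+|\tau|=O(\e)$, and (1) follows.

For (2), write $P=(\mathsf Sx)\cdot\n q+\beta q$, with $\mathsf S$ antisymmetric and $\beta\in\R$. Apply the same expansion with $g=\exp(\e\mathsf S/M)$ and $\tau=-\e\beta/c_0$.\qed

\end{document}
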